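# Extremal real hypersurfaces in arbitrary real varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth real projective variety with a real point contains asymptotically maximal hypersurfaces and complete intersections, with an error term of optimal order. For an arbitrary line bundle, the growth rate of the largest total Betti number of a real divisor equals the volume. These results answer questions of Ancona. We also construct smooth surfaces of degree $D$ in $\mathbb{RP}^3$ with Euler characteristic $\frac23D^3-O(D^{5/2})$. Hence the upper Petrovsky–Oleinik bound is asymptotically sharp, in $\mathbb P^3$ and in every smooth projective threefold with a real point.

## 1. Introduction

Throughout, $X$ is a smooth, geometrically irreducible projective variety over $\mathbb R$, of dimension $n\ge2$, with $\mathbb RX\neq\emptyset$. Bundles, sections and divisors are real unless stated otherwise. Homology has coefficients in $\mathbb Z/2$, and $b=\sum b_i$. The volume of a line bundle is
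$$\operatorname{vol}(L)=\limsup_{d\to\infty} n!\,h^0(L^d)/d^n .$$
It equals $c_1(L)^n$ if $L$ is ample. The bundle $L$ is *big* if its volume is positive.

Let $L$ be ample and let $Z\in|L^d|$ be smooth. The Smith–Thom inequality says that
$$b(\mathbb RZ)\le b(\mathbb CZ)=\operatorname{vol}(L)\,d^n+O(d^{n-1}).\tag{1}$$
For $n=3$, the Comessatti–Petrovsky–Oleinik inequalities say that
$$2-h^{1,1}(Z)\le\chi(\mathbb RZ)\le h^{1,1}(Z)=\tfrac23\operatorname{vol}(L)\,d^3+O(d^2).\tag{2}$$
See [DK] for both. A sequence of hypersurfaces attaining (1) to leading order is called *asymptotically maximal*.

### Previous results

Inequality (1) is sharp in $\mathbb P^2$ (Harnack) and in $\mathbb P^3$ (Viro [V]). We will use the following result of Itenberg and Viro.

**Theorem [IV].** *For fixed $n$ there are smooth hypersurfaces $S\subset\mathbb P^n$ of each degree $m$ with $b(\mathbb RS)=m^n-O(m^{n-1})$.*

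Asymptotically maximal hypersurfaces also exist in toric varieties (Bertrand [Be]) and in surfaces (Gayet–Welschinger [GW, Theorem 5]).

For general $X$ and very ample $L$, the best result is Ancona's [A]: one can achieve $b_i(\mathbb RZ)\ge cd^n$ for $0\le i<n$, with an unspecified $c>0$. His proof is probabilistic, and Lerario and Stecconi [LS] extended the method to singularities of polynomial maps. Ancona asks whether every $X$ contains asymptotically maximal hypersurfaces. He also asks whether bigness is characterized by the growth of real Betti numbers [A, §§1.1, 4.1].

Viro [V] showed that the left inequality in (2) is sharp in $\mathbb P^3$. On the right, the largest Euler characteristic I know of in degree $D$ is asymptotic to $\frac12D^3$. It comes from the surfaces of Bihan [Bi] and Brugallé [Br], which have asymptotically $\frac38D^3$ components.

### New results

**Theorem A.** *Let $L$ be ample and let $E$ be a vector bundle of rank $r$, with $1\le r\le n$. For every large $d$, the bundle $E\otimes L^d$ has a transversal section whose zero locus $Z$ satisfies*
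$$b(\mathbb CZ)-b(\mathbb RZ)=O(d^{n-1}),\qquad b(\mathbb RZ)=\binom{n-1}{r-1}\operatorname{vol}(L)\,d^n+O(d^{n-1}).$$
*The order of the error is optimal. For every $n\geq 2$ there is a pair $(X,L)$ such that all smooth $Z\in|L^d|$ satisfy*
$$b(\mathbb CZ)-b(\mathbb RZ)\ge2d^{n-1}-O(d^{n-2}).$$

**Theorem B.** *For every line bundle $L$,*
$$\lim_{d\to\infty}\ d^{-n}\max_{Z\in|L^d|}b(\mathbb RZ)=\operatorname{vol}(L).$$
*Here $Z$ may be singular, and an empty maximum is $0$. For each $0\le i<n$, the maximum of $b_i(\mathbb RZ)$ has order $d^n$ if and only if $L$ is big.*

The next theorem carries the Betti numbers of any construction in $\mathbb P^n$ over to $X$, with no loss at leading order.

**Theorem C.** *Let $L^k$ be very ample and put $e=k^n\operatorname{vol}(L)$. There is a constant $c$ with the following property. For every large $d$ and every smooth hypersurface $S\subset\mathbb P^n$ of degree $m=\lfloor(d-c)/k\rfloor$, there is a smooth $Z\in|L^d|$ with*
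$$b_i(\mathbb RZ)=e\,b_i(\mathbb RS)+O(d^{n-1})\quad\text{for all } i.$$
*The error is uniform in $S$.*

The last theorem concerns projective space itself.

**Theorem D.** *There are smooth surfaces $S\subset\mathbb P^3$ of each degree $D$ with*
$$\chi(\mathbb RS)=\tfrac23D^3-O(D^{5/2}).$$
*They have at least $\frac13D^3-O(D^{5/2})$ spherical components.*

Applying Theorem C to these surfaces and to those of [Bi, Br], and using (2), gives the following.

**Corollary E.** *Let $n=3$ and let $L$ be ample. As $Z$ ranges over the smooth members of $|L^d|$,*
$$\max\chi(\mathbb RZ)=\tfrac23\operatorname{vol}(L)\,d^3+O(d^{5/2}),\qquad \max b_0(\mathbb RZ)\ge\left(\tfrac38-o(1)\right)\operatorname{vol}(L)\,d^3 .$$

We do not determine the asymptotic maximum of $b_0/D^3$ in $\mathbb P^3$, which remains between $\frac38$ and $\frac5{12}$.

## 2. Transplanting polynomials

Call a pair of positive integers $(k,e)$ *admissible* for $L$ if there are $n$ complex sections of $L^k$ with at least $e$ transversal common zeros outside the base locus of $|L^k|$. We use three standard facts.

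* If $L^k$ is very ample, then $(k,k^n\operatorname{vol}(L))$ is admissible, by Bertini's theorem.
* Every admissible pair satisfies $e\le k^n\operatorname{vol}(L)$. Indeed, resolve the base ideal of $|L^k|$. Then $e$ is at most the top self-intersection of the free part, and this number is the volume of the free part.
* If $L$ is big, then the supremum of $e/k^n$ over admissible pairs is $\operatorname{vol}(L)$. This is Fujita's theorem on moving self-intersection numbers [La, Theorem 11.4.11].

The next lemma uses specialization to a complete intersection, a familiar device for Seshadri constants.

**Lemma 2.1.** *Let $L$ be big, let $(k,e)$ be admissible, and let $E$ have rank $r$. There is a constant $c$ such that, whenever $m\ge0$ and $d\ge km+c$, there are distinct points $q_1,\dots,q_e\in\mathbb RX$ at which the $m$-jets of a section of $E\otimes L^d$ can be prescribed independently.*

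*Proof.* We first work over $\mathbb C$. Let $s_1,\dots,s_n\in H^0(L^k)$ vanish transversally at points $p_1,\dots,p_e$ outside the base locus. Choose $s_0\in H^0(L^k)$ nonzero at every $p_j$. The functions $x_i=s_i/s_0$ are local coordinates at each $p_j$.

Choose a line bundle $B$, frames for it near the $p_i$, and sections $t_1,\dots,t_e$ with $t_j(p_i)=\delta_{ij}$. Consider
$$t_j\,s_0^{m-|\alpha|}s_1^{\alpha_1}\cdots s_n^{\alpha_n}\in H^0(B\otimes L^{km}),\qquad 1\le j\le e,\quad|\alpha|\le m.$$
At $p_i$ this section reads $\delta_{ij}x^\alpha+O(|x|^{|\alpha|+1})$. By triangularity, these sections give a basis of the direct sum of the $m$-jet spaces at $p_1,\dots,p_e$. By semicontinuity, the jet evaluation map of $B\otimes L^{km}$ is surjective on a nonempty Zariski open subset of $X^e$.

Choose $B'$ with $E\otimes B'\otimes B^{-1}$ globally generated. There is then a generically invertible map $B^{\oplus r}\to E\otimes B'$. Since $L$ is big, Kodaira's lemma gives $c$ such that $H^0(L^a\otimes B'^{-1})\ne0$ for all $a\ge c$. So for $d\ge km+c$ there is a generically invertible map
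$$(B\otimes L^{km})^{\oplus r}\to E\otimes L^d .$$
Hence the jet evaluation map of $E\otimes L^d$ is also surjective on a nonempty Zariski open subset of $X^e$.

Since $X$ is smooth and has a real point, $(\mathbb RX)^e$ is Zariski dense and meets this subset. At a real tuple, the evaluation map is the complexification of the real evaluation map, so the latter is surjective too. ∎

We now rescale, as in Viro's gluing method.

**Proposition 2.2.** *In the setting of Lemma 2.1, choose real analytic charts centred at the $q_j$, and real analytic frames of $E\otimes L^d$. Let $P:\mathbb R^n\to\mathbb R^r$ be a polynomial map of degree at most $m$. There are sections $\sigma_t$, $t>0$, such that in each of the $e$ complexified charts*
$$\sigma_t(tu)\longrightarrow P(u)\qquad(t\to0),$$
*locally uniformly for $u\in\mathbb C^n$.*

*Proof.* Let $P_l$ be the homogeneous part of $P$ of degree $l$. Choose a section $\sigma^{(l)}$ whose $m$-jet at every $q_j$ is $P_l$. Put $\sigma_t=\sum_{l\le m}t^{-l}\sigma^{(l)}$. Then
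$$t^{-l}\sigma^{(l)}(tu)=P_l(u)+O(t^{m+1-l}),$$
which proves the claim. ∎

**Remark.** Take $X=\mathbb P^n$, $s_i=\prod_{a=1}^k(x_i-ax_0)$ and $B=\mathcal O(nk)$. The proofs show that a polynomial map of degree $d$ can approximate a given $P$ of degree $m$ on $\lfloor d/(m+n)\rfloor^n$ disjoint discs in the sphere $S^n$. Applied to a polynomial approximation of the local model in [LS, §2.1], this proves [LS, Theorem 1] without probability.

## 3. Proofs of Theorems A, B and C

### 3.1. Homology that survives embedding

For a manifold $V$ without boundary, let $\beta_i(V)$ be the rank of the map from $H_i(V)$ to Borel–Moore homology $H_i^{BM}(V)$. Equivalently, it is the rank of the intersection pairing on $H_i(V)\times H_{\dim V-i}(V)$. Put $\beta=\sum\beta_i$.

If $V$ is semialgebraic, these ranks are finite. They are already attained on a relatively compact open subset, namely any one containing cycles that generate $H_*(V)$. We need three further properties.

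**(i)** Suppose the manifolds $V_j$ are disjoint open subsets of $Y$. If $Y$ is a compact semialgebraic set, then $b_i(Y)\ge\sum\beta_i(V_j)$. If $Y$ is a manifold, then $\beta_i(Y)\ge\sum\beta_i(V_j)$. Both claims follow from the factorization
$$H_i(\sqcup V_j)\to H_i(Y)\to H_i^{BM}(Y)\to H_i^{BM}(\sqcup V_j).$$

**(ii)** $\beta(V\times V')=\beta(V)\beta(V')$, by the Künneth formula.

**(iii)** Let $Y$ be a closed semialgebraic manifold and $H$ a closed semialgebraic subset. Then $\beta(Y\setminus H)\ge b(Y)-2b(H)$ and $\beta_i(Y\setminus H)\ge b_i(Y)-2b(H)$. Indeed, by duality the image of $H_*(Y\setminus H)$ has codimension at most $b(H)$ in $H_*(Y)$, where the pairing is nondegenerate.

We also use the following consequence of the implicit function theorem. Let $V$ be the set of transversal real zeros of a map, and let $V'$ be a relatively compact open subset of $V$. Any map sufficiently $C^1$-close to it near $\overline{V'}$ has a nearby copy of $V'$ as an open subset of its set of transversal real zeros.

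### 3.2. Affine models

**Lemma 3.1.** *For $1\le r\le n$ there are polynomial maps $P:\mathbb R^n\to\mathbb R^r$ of degree at most $m$ whose set $V$ of transversal real zeros satisfies*
$$\beta(V)\ge\binom{n-1}{r-1}m^n-O(m^{n-1}).$$

*Proof.* For $1\le l\le n$, let $g_l(x_0,\dots,x_l)$ define an Itenberg–Viro hypersurface of degree $m-l-1$, in generic coordinates. For $l=1$, take a form with simple real roots. Let $V_l$ be its real zero set in the torus $\{x_0\cdots x_l\ne0\}\subset\mathbb{RP}^l$.

By Smith–Thom and Mayer–Vietoris, the part of the real hypersurface lying in the coordinate hyperplanes has total Betti number $O(m^{l-1})$. So (iii) gives $\beta(V_l)\ge m^l-O(m^{l-1})$.

Define a form of degree $m$ by
$$f=\sum_{0\le a<b\le n}\lambda^{b-a}\,x_a\cdots x_b\;g_{b-a}(x_a,\dots,x_b).$$
Let $f_{ab}$ be obtained from $f$ by setting the variables other than $x_a,\dots,x_b$ to zero. As $\lambda\to\infty$, the form $\lambda^{a-b}f_{ab}$ tends to $x_a\cdots x_b\,g_{b-a}$. Fix a large $\lambda$. By (i), the set $V_{ab}$ of transversal real zeros of $f_{ab}$ in its torus satisfies $\beta(V_{ab})\ge\beta(V_{b-a})$.

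For small $\tau>0$ put
$$P_i(x_1,\dots,x_n)=f(1,\tau^{-i}x_1,\tau^{-2i}x_2,\dots,\tau^{-ni}x_n),\qquad1\le i\le r.$$
Take a sequence $0=a_0<a_1<\dots<a_r=n$. Define $\nu_0=0$, and $\nu_j-\nu_{j-1}=i$ for $a_{i-1}<j\le a_i$. Substitute $x_j=\tau^{\nu_j}u_j$, and put $u_0=1$.

The function $j\mapsto\nu_j-ij$ is minimal exactly on $[a_{i-1},a_i]$. So, after division by a power of $\tau$, the polynomial $P_i$ tends to $f_{a_{i-1}a_i}(u)$ as $\tau\to0$. In the torus coordinates $u_j/u_{j-1}$, these $r$ limiting equations involve disjoint sets of variables, up to monomial factors. Their transversal zero set is therefore $\prod_iV_{a_{i-1}a_i}$. By (ii), it has $\beta\ge m^n-O(m^{n-1})$.

There are $\binom{n-1}{r-1}$ sequences, and they give distinct vectors $\nu$. Compact subsets of the corresponding $u$-tori thus have disjoint images in the $x$-torus for small $\tau$. Now apply (i). ∎

### 3.3. Proof of Theorem A

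**Existence.** Choose $k$ with $L^k$ very ample. Put $e=k^n\operatorname{vol}(L)$ and $m=\lfloor(d-c)/k\rfloor$, with $c$ from Lemma 2.1. Then
$$em^n=\operatorname{vol}(L)\,d^n+O(d^{n-1}).\tag{3}$$
Apply Proposition 2.2 to the map of Lemma 3.1, and fix a small $t$. For large $d$ the bundle $E\otimes L^d$ is globally generated, so an arbitrarily small real perturbation of $\sigma_t$ is transversal on $\mathbb CX$. By (i), its zero locus $Z$ satisfies
$$b(\mathbb RZ)\ge e\,\beta(V)\ge\binom{n-1}{r-1}\operatorname{vol}(L)\,d^n-O(d^{n-1}).$$

For large $d$ the bundle $E\otimes L^d$ is also ample. Sommese's Lefschetz theorem [La, Theorem 7.1.1] says that $\mathbb CZ$ and $\mathbb CX$ have the same cohomology in degrees below $n-r$. With Poincaré duality this gives $b(\mathbb CZ)=|\chi(\mathbb CZ)|+O(1)$. Finally,
$$\chi(\mathbb CZ)=\int_X\frac{c(TX)\,c_r(E\otimes L^d)}{c(E\otimes L^d)}=(-1)^{n-r}\binom{n-1}{r-1}\operatorname{vol}(L)\,d^n+O(d^{n-1}).$$
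Together with the Smith–Thom inequality, this proves both estimates.

**Optimality.** Let $C$ be the plane quartic $x^4+y^4=z^4$. It has $\chi(\mathbb CC)=-4$, and $\mathbb RC$ is one circle. Put $X=C\times\mathbb P^{n-1}$ and $L=\mathcal O_C(1)\boxtimes\mathcal O(1)$.

Let $Z\in|L^d|$ be smooth. For large $d$ the bundle $L^d$ generates $2$-jets. After a small perturbation, which preserves the topology, we may therefore assume that the projection $Z\to C$ has only nondegenerate critical points. Let $N$ be their number over $\mathbb C$, and let $F$ be a smooth fibre over a real point.

We have $\chi(\mathbb CZ)=-4\chi(\mathbb CF)+(-1)^{n-1}N$. By the Lefschetz theorem, this gives
$$b(\mathbb CZ)=N+4b(\mathbb CF)+O(1).$$
Cut $\mathbb RZ$ along $\mathbb RF$. By Morse theory, the resulting cobordism has total Betti number at most $N+b(\mathbb RF)$. Regluing adds at most $b(\mathbb RF)$. So $b(\mathbb RZ)\le N+2b(\mathbb CF)$, and
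$$b(\mathbb CZ)-b(\mathbb RZ)\ge2b(\mathbb CF)-O(1).$$
Since $F$ is a smooth hypersurface of degree $d$ in $\mathbb P^{n-1}$, we have $b(\mathbb CF)=d^{n-1}+O(d^{n-2})$. ∎

### 3.4. Proof of Theorem B

**Lower bound.** We may assume that $L$ is big. For each admissible pair $(k,e)$, Proposition 2.2, Lemma 3.1 and (i) give
$$\liminf_{d\to\infty}d^{-n}\max b(\mathbb RZ)\ge e/k^n.$$
The supremum of the right side is $\operatorname{vol}(L)$.

For an individual $b_i$, start from smooth hypersurfaces $S\subset\mathbb P^n$ with $b_i(\mathbb RS)\ge c'm^n$, $c'>0$, which exist by [A]. Remove a transversal hyperplane, apply (iii), and argue in the same way.

**Upper bound.** Choose an affine open set $U\supset\mathbb RX$, for example the complement of a quadric section without real points. Let $q$ be the sum of the squares of finitely many sections generating $L|_U$. It does not vanish on $\mathbb RX$, so we may replace $U$ by $\{q\ne0\}$. Fix an affine embedding of $U$.

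Let $s\ne0$ be a section of $L^d$, with divisor $Z$. For a generic linear function $\ell$, the function
$$\varphi=\ell-\log(s^2/q^d)$$
is Morse on $\mathbb RX\setminus\mathbb RZ$. It is also proper and bounded below. If it has $N$ critical points, then duality and Morse theory give
$$b(\mathbb RZ)\le b(\mathbb RX)+b(\mathbb RX\setminus\mathbb RZ)\le b(\mathbb RX)+N.$$

Write $\partial$ for the differential. In a local frame of $L$,
$$s\,\partial\varphi=s\,\partial\ell-2\,\partial s+d\cdot s\,\partial q/q.$$
This is a global section of $\Omega^1_X(A)\otimes L^d$, where $A$ is an effective divisor supported outside $U$ and independent of $d$, $s$ and $\ell$. The critical points of $\varphi$ are transversal zeros of this section. In particular $N$ is finite.

Fix a very ample $B$ such that $\mathcal Hom(\Omega_X^1(A),B)$ is globally generated. A general map $\Omega^1_X(A)\to B^{\oplus n}$ is invertible at the $N$ critical points. These points are then transversal common zeros of $n$ sections of $L^d\otimes B$. They are not base points, because $s$ does not vanish there. By the second fact in Section 2,
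$$N\le\operatorname{vol}(L^d\otimes B)=\operatorname{vol}(L)\,d^n+o(d^n).$$
The last equality uses the homogeneity and continuity of the volume [La, Theorem 2.2.44]. ∎

### 3.5. Proof of Theorem C

Choose a hyperplane $H$ transversal to $S$, and write $S\setminus H=\{P=0\}$ in affine coordinates. Let $W$ be the intersection of this complex affine hypersurface with a large closed ball centred at the origin. Then $W$ is a compact manifold with boundary. It is a deformation retract of $\mathbb CS\setminus\mathbb CH$, and its real part is a deformation retract of $\mathbb RS\setminus\mathbb RH$.

We have $b(\mathbb CS)=m^n+O(m^{n-1})$ and $b(\mathbb CS\cap\mathbb CH)=O(m^{n-1})$. By duality and (iii), both $b(W)$ and $\beta(\operatorname{int}W)$ equal $m^n+O(m^{n-1})$.

Apply Proposition 2.2 and perturb slightly to obtain a smooth $Z\in|L^d|$. By the equivariant isotopy lemma, $\mathbb CZ$ contains $e$ disjoint conjugation-invariant copies of $W$, each equivariantly diffeomorphic to $W$. Let $\mathcal W$ be their union.

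The map $H_*(\mathcal W)\to H_*(\mathbb CZ)$ has rank at least $e\,\beta(\operatorname{int}W)$. By (1) and (3), its source and its target both have dimension $em^n+O(d^{n-1})$. Hence $b(\mathbb CZ,\mathcal W)=O(d^{n-1})$. Smith's inequality for pairs now gives
$$b(\mathbb RZ,\mathbb R\mathcal W)\le b(\mathbb CZ,\mathcal W)=O(d^{n-1}).$$
Also $b(\mathbb RS,\mathbb RW)=b(\mathbb RS\cap\mathbb RH)=O(m^{n-1})$. The exact sequences of these two real pairs prove the theorem. All errors were bounded by complex Betti numbers, which do not depend on $S$. ∎

## 4. Proof of Theorem D

A general rational ruled surface of degree $d$ has about $d^3/6$ triple points, and its plane sections have about $d^2/2$ nodes. We want triple points with three real sheets, and nodes with two conjugate branches. We obtain these on two different real ruled surfaces and join the two surfaces by a family. We then let the height coordinate run through this family, at a negligible cost in degree.

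### 4.1. A family of ruled surfaces

**Lemma 4.1.** *For every even $d\ge8$ there is a real polynomial $R(z;x)$, where $x=(x_1,x_2,x_3)$, with $\deg_xR\le d$, $\deg_zR\le3d$, and the following properties.*

**(a)** *There are $\binom{d-4}3$ points $q\in\mathbb R^3$ such that $R=h_1h_2h_3$ near $(0;q)$. The $h_i$ are real analytic and vanish at $(0;q)$. Any three of the four covectors $\partial_xh_1,\partial_xh_2,\partial_xh_3,\partial x_3$ are independent there.*

**(b)** *There are $\binom{d-1}2$ points $q\in\mathbb R^2\times\{0\}$ such that $R=\pm(\xi^2+\eta^2)$ near $(1;q)$. The functions $\xi,\eta$ are real analytic and vanish at $(1;q)$. The Jacobian $\partial(\xi,\eta)/\partial(x_1,x_2)$ is nonzero there.*

*Proof.* Put $d=2k$. We use real polynomial maps $\phi(t,s)\in\mathbb C^4$ of degree at most $k$ in $t$ and at most $1$ in $s$. Write $[\phi]$ for the induced rational map to $\mathbb P^3$, and use the affine chart $x_0=1$.

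*Step 1: solitary nodes.* We use the curve
$$\gamma(t)=\big(t^d,(1-t)^d\big),$$
which appears in [KO]; see also [BL]. The point $\gamma(t)$ determines $|t|$ and $|1-t|$, so it determines $t$ up to conjugation. In particular a real $t$ is the only preimage of its image. So $\gamma$ is birational onto an irreducible curve $\Gamma$ of degree $d$.

Take integers $a,b\ge1$ with $a+b<d$. Let $t$ be the upper apex of the triangle with base $[0,1]$ and base angles $\pi a/d$ and $\pi b/d$. Then $\gamma(t)=\gamma(\bar t)$ is real. In logarithmic coordinates, the two branches have slopes $-t/(1-t)$ and its conjugate. These differ because $t$ is not real. We obtain $\binom{d-1}2$ distinct ordinary nodes of $\Gamma$, each with conjugate branches.

Write $(1-t)^d=A(t)+t^kB(t)$ with $\deg A,\deg B\le k$, and put
$$\phi^1(t,s)=\big(1,\ t^ks,\ A(t)+sB(t),\ s-t^k\big).$$
The curve $s=t^k$ maps onto $\Gamma\subset\{x_3=0\}$. At the preimages of the nodes, $[\phi^1]$ is an immersion transversal to this plane.

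*Step 2: real triple points.* We use the classical degeneration of a scroll to a chain of planes. Choose generic $v_0,\dots,v_{d+1}\in\mathbb R^4$. For $1\le j\le d$, let $H_j\subset\mathbb P^3$ be the plane spanned by $v_{j-1},v_j,v_{j+1}$.

No four of these planes meet. Indeed, this is a Zariski open condition. It can be satisfied by starting from general planes $H_{-1},\dots,H_{d+2}$ and letting $v_j$ represent $H_{j-1}\cap H_j\cap H_{j+1}$.

There are $\binom{d-4}3$ triples $i<j<l$ with $j-i\ge3$ and $l-j\ge3$. For such a triple, the three triangles have no vertex in common. By genericity, the point $q=H_i\cap H_j\cap H_l$ lies in the affine chart and on none of the lines spanned by their sides. Also, none of the three double lines through $q$ is parallel to $\{x_3=0\}$.

Put $\mu_{2a}=t^a$ and $\mu_{2a+1}=t^as$. For $\tau>0$ consider
$$\phi_\tau=\sum_{i=0}^{d+1}\tau^{i^2}\mu_i\,v_i .$$
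Fix $j$. Let $w_i=(i-j)^2$ if $i-j$ is even, and $w_i=(i-j)^2-1$ otherwise. Both $i$ and its parity are linear functions of the exponent vector of $\mu_i$. So $i^2-w_i$ is an affine function of that vector.

Rescaling $t$, $s$ and $\phi_\tau$ by powers of $\tau$ therefore turns $\phi_\tau$ into $\sum\tau^{w_i}\mu_iv_i$. We have $w_i=0$ for $|i-j|\le1$, and $w_i>0$ otherwise. As $\tau\to0$, the rescaled map tends to
$$\mu_{j-1}v_{j-1}+\mu_jv_j+\mu_{j+1}v_{j+1}.$$
This induces a real isomorphism from $(\mathbb C^*)^2$ onto $H_j$ minus the three side lines.

So for small $\tau$, near each point $q$ above, $[\phi_\tau]$ has three real immersed sheets that are $C^1$-close to the three planes. They meet transversally at a real point $q_\tau$, and their double curves are transversal to the level sets of $x_3$.

Moreover, for small $\tau$, every nonzero form of degree $d$ vanishing on the image has multiplicity at most $3$ at $q_\tau$. Otherwise, normalize such forms and pass to a limit as $\tau\to0$. The limit vanishes on all $d$ planes, so it is the product of their equations. It would have multiplicity at least $4$ at $q$, a contradiction.

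Fix such a small $\tau$ and put $\phi^0=\phi_\tau$.

*Step 3: the family.* Put $\phi^z=(1-z)\phi^0+z\phi^1$. Let $\Sigma\subset\mathbb C\times\mathbb P^3$ be the Zariski closure of the image of
$$\Phi(z,t,s)=\big(z,[\phi^z(t,s)]\big).$$
It is an irreducible hypersurface dominating $\mathbb C$. Let $R(z;x_0,\dots,x_3)$ be its irreducible real equation, homogeneous in the $x_i$. By irreducibility, $R(z;\cdot)\ne0$ for every $z$.

We bound the degrees of $R$ by the multihomogeneous Bézout theorem.

* The points of $\Sigma$ on a general line in a general fibre $\{z\}\times\mathbb P^3$ come from isolated solutions of two equations of bidegree $(k,1)$. So $\deg_xR\le2k=d$.
* The points of $\Sigma$ on a general line $\mathbb C\times\{x\}$ come from isolated solutions of three equations of multidegree $(1,k,1)$. So $\deg_zR\le6k=3d$.

The closure of the image of $[\phi^1]$ is an irreducible surface that contains $\Gamma$ and is not the plane $x_3=0$. Its degree is therefore at least $d$, and $R(1;\cdot)$ vanishes on it. It follows that $R$ has degree exactly $d$ in $x_0,\dots,x_3$, and that $R(1;\cdot)$ restricts on $x_3=0$ to a reduced equation of $\Gamma$. From now on set $x_0=1$.

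*Step 4: local equations.* Near $(0;q_\tau)$, the map $\Phi$ has three distinct real immersed sheets $\{h_i=0\}$. The polynomial $R$ vanishes on each, so $h_1h_2h_3$ divides $R$ locally. By Step 2, $R(0;\cdot)$ has multiplicity at most $3$ at $q_\tau$, so the quotient is a unit. Absorbing it into $h_1$ gives (a).

Let $q$ be one of the nodes from Step 1. Near $(1;q)$, the map $\Phi$ has two conjugate immersed sheets $\{\xi\pm i\eta=0\}$. So $\xi^2+\eta^2$ divides $R$. The quotient is a real unit, because $\Gamma$ has multiplicity $2$ at $q$. Absorb the square root of its absolute value into $\xi$ and $\eta$. The Jacobian condition in (b) expresses the transversality of the two branches of $\Gamma$. ∎

### 4.2. The surface

Let $D$ be large. Choose an even $d=\sqrt D+O(1)$ and put $M=\lfloor D/d\rfloor-4$. In the spirit of Chmutov's construction (see [BL]), we substitute a polynomial with many real roots for each coordinate.

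Let $z_0=1$, and let $z_1,\dots,z_M$ be distinct real numbers close to $0$. For a large constant $K$ put
$$U(t)=K\prod_{j=0}^M(t-z_j),\qquad H(u,v,z)=R\big(z;U(u),U(v),U(z)\big).$$
Then $\deg H\le d(M+1)+3d\le D$.

On any fixed bounded interval, $U$ has inverse branches $\psi_j$ with $\psi_j(0)=z_j$, once $K$ is large. They converge in $C^1$ to the constants $z_j$ as $K\to\infty$. Near $(z_a,z_b,z_c)$ we may use $x=(U(u),U(v),U(z))$ as coordinates. In these coordinates
$$H=R(\psi_c(x_3);x),$$
and $\partial z$ is a nonzero multiple of $\partial x_3$.

First take $a,b,c\ge1$. The factors $h_i(\psi_c(x_3);x)$ are $C^1$-close to $h_i(0;x)$. By (a), $H$ has
$$T=M^3\binom{d-4}3$$
real triple points with $z$ close to $0$. At each of them, $H$ is a product of three real local coordinates, and $\partial z$ has three nonzero coefficients in these coordinates.

Next take $a,b\ge1$ and $c=0$. By (b), there are $M^2\binom{d-1}2$ real points of the plane $z=1$ near which $(\xi,\eta,z)$ are coordinates and $H=\pm(\xi^2+\eta^2)$.

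Let $g(z)$ have degree $dM$, with distinct real roots. Choose the roots so close to $1$ that, for every root $\zeta$, the point $(0,0,\zeta)$ lies in each of these last charts. Then $g$ does not vanish at the triple points. For small real $\varepsilon\ne0$, put
$$P=H+\varepsilon g(z).$$

### 4.3. Critical points of the height

We locate almost all complex critical points of the function $z$ on $\{P=0\}$.

**Near $z=1$.** The surface is $\pm(\xi^2+\eta^2)+\varepsilon g(z)=0$. For each root $\zeta$ of $g$, it is smooth at $(0,0,\zeta)$, and $z$ has a nondegenerate real local extremum there. This gives
$$Q=dM^3\binom{d-1}2$$
local extrema.

**Near a triple point.** Let $z_*$ be its height. After rescaling the three factors and absorbing a unit, we have real coordinates $y_1,y_2,y_3$ in which
$$z-z_*=y_1+y_2+y_3+O(|y|^2),\qquad H/g=\kappa\,y_1y_2y_3,$$
with a constant $\kappa\ne0$. The surface is $y_1y_2y_3=\lambda^3$, where $\lambda$ is the real cube root of $-\varepsilon/\kappa$.

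Substitute $y=\lambda w$. As $\varepsilon\to0$, the function $(z-z_*)/\lambda$ converges locally uniformly to $w_1+w_2+w_3$ on the complex surface $w_1w_2w_3=1$. This limit has three nondegenerate critical points $(\omega,\omega,\omega)$, where $\omega^3=1$. One is a real local minimum, and the other two are not real. So for small $\varepsilon$, each triple point gives one real local extremum and two nonreal critical points of $z$, all nondegenerate.

### 4.4. Conclusion

Perturb $P$ slightly to a generic real polynomial of degree $D$. It defines a smooth surface $S\subset\mathbb P^3$, transversal to the plane at infinity and to the axis of the pencil $z=\text{const}$. The function $z$ has exactly $D(D-1)^2$ complex critical points on $S$, all nondegenerate.

The critical points found above persist, with their types. So there are at least $T+Q$ real local extrema and at least $2T$ nonreal critical points. The number of real saddles is therefore at most $D^3-3T-Q$.

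Let $\widetilde S$ be the blow-up of $S$ at the base points of the pencil. Then $z:\mathbb R\widetilde S\to\mathbb{RP}^1$ is a circle-valued Morse function. Hence
$$\chi(\mathbb RS)\ge\chi(\mathbb R\widetilde S)=\#\{\text{extrema}\}-\#\{\text{saddles}\}\ge4T+2Q-D^3.$$
Our choice of $d$ and $M$ gives $dM=D-O(\sqrt D)$, so
$$T=\tfrac16D^3-O(D^{5/2}),\qquad Q=\tfrac12D^3-O(D^{5/2}).$$
Thus $\chi(\mathbb RS)\ge\frac23D^3-O(D^{5/2})$. The matching upper bound is (2).

A component of positive Euler characteristic is a sphere or a projective plane. There is at most one projective plane, since two one-sided closed surfaces in $\mathbb{RP}^3$ must meet. So $\mathbb RS$ has at least $(\chi(\mathbb RS)-1)/2$ spherical components. ∎
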